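\documentclass{amsart}
\usepackage{amssymb,mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}[thm]{Question}

\newcommand\LL{{\mathscr L}}
\newcommand\LLp{{\widehat{\mathscr L}}}
\newcommand\DD{{\mathscr D}}
\newcommand\MM{{\mathscr M}}
\newcommand\NN{{\mathscr N}}
\newcommand\II{{\mathscr I}}
\newcommand\W{{\mathscr W}}
\newcommand\mm{{\mathfrak m}}
\newcommand\Der{\operatorname{\mathfrak{Der}}}
\newcommand\ad{\operatorname{ad}}

\begin{document}
\title{Simple algebraic Lie algebras of slow growth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
  We construct, over every field of positive characteristic and for
  every real $\alpha\ge1$, a finitely generated simple Lie algebra of
  Gelfand--Kirillov dimension $\alpha$ all of whose inner derivations
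  are algebraic. The Kurosh problem therefore has a negative answer
  for simple Lie algebras, already in dimension~$1$, and simple Lie
  algebras have no gap between dimensions $1$ and~$2$. The algebras
  are self-similar up to an error term, which destroys all their
  quotients but does not change their dimension.
\end{abstract}
\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
Counterexamples to problems of Burnside type usually come with
credentials: a long list of finite quotients, which certify that they
are infinite. A simple example has to travel without papers.

Call a Lie algebra \emph{algebraic} if each inner derivation $\ad w$
is annihilated by a non-zero polynomial. The Kurosh problem asks
whether a finitely generated algebraic algebra is finite
dimensional. Golod~\cite{golod} showed that it need not be.
Petrogradsky~\cite{petrogradsky:sila} and Shestakov and
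Zelmanov~\cite{shestakov-z} found nil Lie algebras of polynomial
growth in characteristic~$p$, and
Petrogradsky~\cite{petrogradsky:clover} later brought the growth down
to quasi-linear. Bartholdi~\cite{bartholdi} explained such examples by
\emph{self-similarity}: they embed in a wreath product
$X\otimes\LL\rtimes\Der X$, and both their growth and their nillity
can be read off this embedding. All these algebras are residually
nilpotent, as are those of Bahturin and Olshanskii~\cite{bahturin-o}.

We are concerned with the opposite extreme: \emph{can an infinite
  dimensional, finitely generated, algebraic Lie algebra be simple,
  and if so how slowly can it grow?} The corresponding question for
groups was answered by Nekrashevych~\cite{nekrashevych:simple}, with
simple periodic groups of intermediate growth. For associative
algebras of finite Gelfand--Kirillov dimension it was posed by Bell,
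Small and Smoktunowicz~\cite[Question~3]{bell-s-s}. We have found
neither a statement nor an answer in print for Lie algebras.

\begin{thm}\label{thm:main}
  Let $\Bbbk$ be a field of characteristic $p>0$, and let $\alpha\ge1$
  be a real number. There is a finitely generated Lie algebra $\LL$
  over $\Bbbk$ that is simple, algebraic, and of Gelfand--Kirillov
  dimension $\alpha$. These properties persist under every extension
  of scalars.

  Furthermore, $\LL$ generates a restricted Lie algebra $\LLp$, again
  of Gelfand--Kirillov dimension $\alpha$, that has no restricted
  ideals except $0$ and $\LLp$, and in which every element generates a
  finite dimensional restricted subalgebra.
\end{thm}

An infinite dimensional, finitely generated Lie algebra has
Gelfand--Kirillov dimension at least $1$, so all possible finite
values occur. The field may be finite, or uncountable.

The range $1<\alpha<2$ seems to be new even if algebraicity is not
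required. Lie algebras of these dimensions were known
\cite{petrogradsky:nonintegral}, but not simple ones.
Nekrashevych~\cite{nekrashevych:groupoids} constructed simple
associative algebras of every dimension $\ge2$, from which one may
derive simple Lie algebras. That route stops at~$2$: by Bergman's gap
theorem~\cite{krause-l} and by~\cite{small-s-w}, a finitely generated
simple associative algebra of dimension $<2$ is finite
dimensional. We also mention the recently announced counterexample to
the Kurosh problem for division rings~\cite{openai}. It is a simple
algebraic associative algebra, but lives over a countable field of
characteristic~$0$.

A self-similar Lie algebra maps to $\Der X$, so it comes with finite
dimensional quotients. In~\S\ref{ss:def} we therefore add to a family
of self-similar generators one more generator $\eta$, which violates
the wreath recursion at every level: it differentiates shallow
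variables, with coefficients that depend on much deeper ones. The
violation is large enough to make the algebra simple
(\S\ref{ss:simple}). It is also small enough for two arguments
from~\cite{bartholdi} to survive: the computation of growth by
contraction (\S\ref{ss:growth}), and the criterion for nillity by
``evanescence'', which becomes a criterion for algebraicity
(\S\ref{ss:algebraic}).

The last of these arguments goes back to~\cite{shestakov-z}. The use
of divided power algebras of varying heights to adjust the growth is
Petrogradsky's~\cite{petrogradsky:clover}. The overall plan, of
forcing a simple locally finite subalgebra inside a finitely generated
algebra of bounded type, is modelled on what Nekrashevych does for
groups in~\cite{nekrashevych:simple}.

\subsection{Preliminaries}\label{ss:notation}
Throughout, $\Bbbk$ is a field of characteristic $p>0$. The
derivations of a commutative $\Bbbk$-algebra $R$ form a restricted Lie
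algebra $\Der R$, see~\cite[Chapter~V]{jacobson}. For $f,g\in R$ and
$\delta,\tau\in\Der R$ we have
\begin{equation}\label{eq:bracket}
  [f\delta,g\tau]=f\delta(g)\tau-g\tau(f)\delta+fg[\delta,\tau].
\end{equation}
A \emph{$p$-polynomial} is a linear combination of the
$T^{p^s}$, $s\ge0$.

Given a finite dimensional subspace $S$ of a restricted Lie algebra,
set $S_1=S$. For $n>1$ let $S_n$ be spanned by $S_{n-1}$, by the
$[S_{n'},S_{n''}]$ with $n'+n''=n$, and, if $p\mid n$, by the $w^p$
with $w\in S_{n/p}$. Define $S_n^\circ$ in the same manner, omitting
the $p$th powers. The \emph{Gelfand--Kirillov dimension} of the Lie
algebra generated by $S$ is $\limsup\log\dim S_n^\circ/\log n$. That
of the restricted Lie algebra generated by $S$ is
$\limsup\log\dim S_n/\log n$.

The \emph{divided power algebra} $\Bbbk[x;a]$ has basis
$\{x^{(n)}\mid 0\le n<p^a\}$ and product
$x^{(n)}x^{(n')}=\binom{n+n'}{n}x^{(n+n')}$. We write $x$ for
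$x^{(1)}$. The derivation $\partial\colon x^{(n)}\mapsto x^{(n-1)}$
satisfies $\partial^{p^a}=0$, and $x\partial$ multiplies $x^{(n)}$ by
$n$. As an algebra, $\Bbbk[x;a]$ is the truncated polynomial ring
$\Bbbk[y_0,\dots,y_{a-1}]/(y_0^p,\dots,y_{a-1}^p)$ on the
$y_s=x^{(p^s)}$, and $x^{(p^a-1)}$ is a non-zero multiple of
$(y_0\cdots y_{a-1})^{p-1}$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Almost self-similar Lie algebras}\label{ss:def}
\subsection{Alphabets}
Fix $\alpha\ge1$ and an integer $m\ge\max\{2,\alpha\}$. For $j\ge0$ put
\[a_j=j+1,\qquad
  b_j=\max\Big\{1,\Big\lfloor\frac{\alpha-1}{m-1}a_j\Big\rfloor\Big\},\qquad
  \nu_j=a_j+(m-1)b_j,\]
so $1\le b_j\le a_j$ and $\nu_j=\alpha a_j+O(1)$. The \emph{alphabet at
  level $j$} is
\[X_j=\Bbbk[x_{j,1};a_j]\otimes\Bbbk[x_{j,2};b_j]\otimes\cdots\otimes\Bbbk[x_{j,m};b_j].\]
It is a truncated polynomial ring in $\nu_j$ variables, and carries
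commuting derivations $\partial_{j,1},\dots,\partial_{j,m}$. Let
$\varpi_j$ be its maximal ideal, and $\theta_j$ its top monomial. Then
\begin{equation}\label{eq:theta}
  \varpi_j\theta_j=0,\qquad\theta_j\in\varpi_j^{(p-1)\nu_j},\qquad
  x_{j,i}\partial_{j,i}(\theta_j)=-\theta_j,
\end{equation}
and all monomials of $X_j$ are obtained from $\theta_j$ by applying the
$\partial_{j,i}$ repeatedly.

For $j\le l$ write
\[R_{j,l}=X_j\otimes\cdots\otimes X_{l-1},\qquad
  \theta_{j,l}=\theta_j\cdots\theta_{l-1},\]
with $R_{j,j}=\Bbbk$ and $\theta_{j,j}=1$. Set $R_j=R_{0,j}$ and
$R=\bigcup_jR_j$. Then $\dim R_j=p^{N_j}$, where
$N_j=\nu_0+\dots+\nu_{j-1}$.

We view $\DD_j=\Der R_j$ as a restricted subalgebra of $\Der R$, by
letting it annihilate $X_l$ for all $l\ge j$. Its dimension is
$N_jp^{N_j}$. It contains the Lie subalgebra
\[\W_j=\sum_{l<j}\sum_{i=1}^mR_j\partial_{l,i},\]
and we set $\W=\bigcup_j\W_j$.

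\subsection{Generators}
Define levels $J_0<J_1<\cdots$ by
\begin{equation}\label{eq:J}
  J_0=1,\qquad J_{r+1}=J_r+\dim\DD_{J_r}+2.
\end{equation}
Consider
\[\xi_i=\sum_{l\ge0}\theta_{0,l}\,\partial_{l,i}\quad(1\le i\le m),\qquad
  \eta=\sum_{s\ge0}\theta_{0,J_{s+1}}\,\partial_{J_s-1,1}.\]
These are derivations of $R$, because each element of $R$ is
annihilated by almost all the $\partial_{l,i}$.

\begin{defn}
  Let $S$ be the span of $\W_1$ and $\xi_1,\dots,\xi_m,\eta$. We denote
  by $\LL$ the Lie subalgebra of $\Der R$ generated by $S$, and by
  $\LLp$ the restricted subalgebra generated by $S$.
\end{defn}

\subsection{The recursion}
The $\xi_i$ are self-similar. Writing
$\xi_i^{(j)}=\sum_{l\ge j}\theta_{j,l}\partial_{l,i}$, we have
$\xi_i=\xi_i^{(0)}$ and
\begin{equation}\label{eq:rec}
  \xi_i^{(j)}=\partial_{j,i}+\theta_j\,\xi_i^{(j+1)}.
\end{equation}

\begin{lem}\label{lem:transitive}
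  For $j\le l$, the space $R_{j,l}$ is stable under
  $\xi_1^{(j)},\dots,\xi_m^{(j)}$, and is generated by $\theta_{j,l}$
  as a module over these operators.
\end{lem}
\begin{proof}
  Stability is clear. For generation we use induction on $l-j$, the
  case $l=j$ being trivial. Let $V$ be the submodule generated by
  $\theta_{j,l}$, and consider $g\in R_{j+1,l}$ with $\theta_jg\in V$.
  If $f\in X_j$ is a monomial $\neq1$, then
  $\xi_i^{(j)}(fg)=\partial_{j,i}(f)g$ by~\eqref{eq:theta}
  and~\eqref{eq:rec}. So $X_jg\subseteq V$. In particular $g\in V$, and
  $V$ contains $\xi_i^{(j)}(g)=\theta_j\xi_i^{(j+1)}(g)$.

  The space $\{g\in R_{j+1,l}\mid\theta_jg\in V\}$ therefore contains
  $\theta_{j+1,l}$ and is stable under the $\xi_i^{(j+1)}$. By
  induction it equals $R_{j+1,l}$, and so $V=R_{j,l}$.
\end{proof}

Fix now a level $j\ge1$, and let $r$ be such that $J_r\le j<J_{r+1}$. Put
\[\varphi_j=\theta_{j,J_{r+1}},\qquad
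  \eta^{(j)}=\sum_{s>r}\theta_{j,J_{s+1}}\,\partial_{J_s-1,1}.\]
Like the $\xi_i^{(j)}$, the derivation $\eta^{(j)}$ only involves levels
$\ge j$, and so commutes with $\DD_j$. The generators decompose as
\begin{equation}\label{eq:decomp}
  \begin{aligned}
    \xi_i&=\bar\xi_i+\theta_{0,j}\,\xi_i^{(j)},\\
    \eta&=\bar\eta+\theta_{0,j}\,\eta^{(j)}+\theta_{0,j}\,\varphi_j\,\partial_{J_r-1,1}.
  \end{aligned}
\end{equation}
Here $\bar\xi_i\in\W_j$ is the sum of the terms of $\xi_i$ with $l<j$,
and $\bar\eta\in\W_j$ is the sum of the terms of $\eta$ with $s<r$.
Without its very last term, \eqref{eq:decomp} would be a wreath
recursion over the alphabet $R_j$. That term is the error mentioned in
the introduction. We make room for it by setting
\[\MM_j=\varphi_j\DD_j+R_j\eta^{(j)}+\sum_{i=1}^mR_j\xi_i^{(j)}.\]

\begin{lem}\label{lem:module}
  Every element of $\DD_j+\MM_j$ is uniquely of the form
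  \[y+\varphi_jy'+f\eta^{(j)}+\sum_if_i\xi_i^{(j)},\qquad
    y,y'\in\DD_j,\quad f,f_i\in R_j.\]
  We have $[\DD_j,\MM_j]\subseteq\MM_j$. More precisely, for
  $y,y'\in\DD_j$, $f\in R_j$ and $\tau\in\{\eta^{(j)},\xi_i^{(j)}\}$,
  \[[y,\varphi_jy']=\varphi_j[y,y'],\qquad[y,f\tau]=y(f)\tau.\]
\end{lem}
\begin{proof}
  The formulas follow from~\eqref{eq:bracket}. Suppose that the
  displayed sum vanishes, and write $R=R_j\otimes R'$ with
  $R'=\bigcup_lR_{j,l}$. Evaluating on $R_j$ gives $y=y'=0$, because
  $1$ and $\varphi_j$ are linearly independent in $R'$.

  It remains to see that $\eta^{(j)},\xi_1^{(j)},\dots,\xi_m^{(j)}$ are
  linearly independent derivations of $R'$. This holds because
  $\xi_i^{(j)}(x_{j,i'})=\delta_{ii'}$, while $\eta^{(j)}$ is non-zero
  and takes values in the maximal ideal of $R'$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Growth and contraction}\label{ss:growth}
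Define the \emph{dilations} $\lambda_j$ and the \emph{scales} $d_j$ by
\[\lambda_j=1+(p^{a_j}-1)+(m-1)(p^{b_j}-1),\qquad d_j=\lambda_0\cdots\lambda_{j-1},\]
with $d_0=1$. Note that $\lambda_j\ge3$ and
$p^{a_j}\le\lambda_j\le mp^{a_j}$.

Fix $j\ge1$. We grade $R$ by giving $x_{l,i}^{(n)}$ degree $nd_l$ if
$l<j$, and degree $0$ if $l\ge j$. For $l<j$ the degree of $\theta_l$
is $(\lambda_l-1)d_l=d_{l+1}-d_l$. So $\theta_{0,l}$ has degree $d_l-1$
for all $l\le j$, and all degrees in $R$ lie between $0$ and $d_j-1$.

Let $F_e$ denote the space of linear operators on $R$ that lower
degrees by at most $e$. Then
\[F_e\subseteq F_{e+1},\qquad F_eF_{e'}\subseteq F_{e+e'},\qquad
  F_e=0\text{ for }e\le-d_j.\]

\begin{lem}[Contraction]\label{lem:contraction}
  Set $c=d_j-d_{j-1}$. For all $n\le d_{j-1}$ we have $F_{n-2c}=0$ and
  \[S_n\subseteq(\DD_j\cap F_n)+(\MM_j\cap F_{n-c}).\]
  In particular, every element of $\LLp$ lies in $\DD_j+\MM_j$ for all
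  sufficiently large $j$.
\end{lem}
\begin{proof}
  First, $n-2c\le3d_{j-1}-2d_j\le-d_j$, so $F_{n-2c}=0$.

  We prove the inclusion by induction on $n$. Each $\bar\xi_i$ lowers
  degrees by exactly $1$, and $\bar\eta$ and $\W_1$ lie in $F_1$. The
  terms $\theta_{0,j}\xi_i^{(j)}$ and $\theta_{0,j}\eta^{(j)}$
  in~\eqref{eq:decomp} lie in $F_{1-d_j}$. Since $J_r-1\le j-1$, the
  error term lies in $F_{d_{j-1}+1-d_j}=F_{1-c}$. This settles $n=1$.

  Consider $y+\mu\in S_{n'}$ and $y'+\mu'\in S_{n''}$, decomposed as in
  the statement, with $n'+n''=n$. Then $[\mu,\mu']\in F_{n-2c}=0$, so
  \begin{equation}\label{eq:contr}
    [y+\mu,y'+\mu']=[y,y']+\big([y,\mu']+[\mu,y']\big),
  \end{equation}
  which has the required form by Lemma~\ref{lem:module}.

  Consider finally $y+\mu\in S_{n/p}$. In the expansion of $(y+\mu)^p$,
  the products with at least two factors $\mu$ lie in $F_{n-2c}=0$. The
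  products with exactly one such factor add up to
  $(\ad y)^{p-1}(\mu)$. So $(y+\mu)^p=y^p+(\ad y)^{p-1}(\mu)$ has the
  required form too.
\end{proof}

\begin{lem}\label{lem:lower}
  For $j\ge1$ and $n=d_{j-1}$ we have $\dim S_n^\circ\ge\dim R_{j-1}$.
\end{lem}
\begin{proof}
  For $t<d_{j-1}$, consider
  $w=[\xi_{i_1},[\xi_{i_2},\dots,[\xi_{i_t},\eta]\cdots]]\in S_n^\circ$.
  By~\eqref{eq:contr} and Lemma~\ref{lem:module}, the coefficient of
  $\eta^{(j)}$ in $w$ is
  \[\bar\xi_{i_1}\cdots\bar\xi_{i_t}(\theta_{0,j})\in R_j.\]
  The $\bar\xi_i$ agree with the $\xi_i$ on $R_j$, and lower degrees by
  exactly $1$. By Lemma~\ref{lem:transitive} these coefficients
  therefore span, for fixed $t$, the homogeneous component of $R_j$ of
  degree $d_j-1-t$. As $t$ varies we obtain all components of degree at
  least $d_j-d_{j-1}=\deg\theta_{j-1}$, and their sum contains
  $R_{j-1}\theta_{j-1}$.
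\end{proof}

\begin{prop}\label{prop:GK}
  Both $\LL$ and $\LLp$ have Gelfand--Kirillov dimension $\alpha$. In
  fact, $\dim S_n^\circ$ and $\dim S_n$ are both $n^{\alpha+o(1)}$.
\end{prop}
\begin{proof}
  Let $j\ge1$ be such that $d_{j-1}\le n\le d_j$. By
  Lemma~\ref{lem:lower} at level $j$, and Lemma~\ref{lem:contraction}
  at level $j+1$,
  \[p^{N_{j-1}}\le\dim S_n^\circ\le\dim S_n\le(2N_{j+1}+m+1)\,p^{N_{j+1}}.\]
  Now $\log_pd_j=j^2/2+O(j)$, while $N_j=\alpha j^2/2+O(j)$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Simplicity}\label{ss:simple}
\subsection{Finitary derivations}
We now put the error term to use. It allows us to multiply shallow
derivations by deep functions, and thereby to cut the infinite sums
$\xi_i$ into their individual terms.

\begin{prop}\label{prop:W}
  The algebra $\LL$ contains $\W$.
\end{prop}
\begin{proof}
  We have $\W_{J_0}\subseteq S$. Write $J=J_r$ and $J'=J_{r+1}$, and
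  assume $\W_J\subseteq\LL$; we show $\W_{J'}\subseteq\LL$. Abbreviate
  $x=x_{J-1,1}$ and $\partial=\partial_{J-1,1}$.

  By~\eqref{eq:decomp} at level $J$, we have
  $\theta_{0,J}\xi_i^{(J)}\in\LL$. Applying the $\ad\partial_{l,i'}$
  with $l<J$ gives
  \begin{equation}\label{eq:step1}
    R_J\,\xi_i^{(J)}\subseteq\LL\quad\text{for all }i.
  \end{equation}

  Similarly, $\LL$ contains
  $\theta_{0,J}\eta^{(J)}+\theta_{0,J}\theta_{J,J'}\partial$. The two
  summands are eigenvectors of $\ad(x\partial)$, with the distinct
  eigenvalues $-1$ and $-2$. So both belong to $\LL$. Applying the
  $\ad\partial_{l,i'}$ with $l<J$ to the second one gives
  $R_J\theta_{J,J'}\partial\subseteq\LL$. For $f\in R_J$ and
  $g\in R_{J,J'}$ we have
  $[\xi_i^{(J)},fg\partial]=f\xi_i^{(J)}(g)\partial$. Hence,
  by~\eqref{eq:step1} and Lemma~\ref{lem:transitive},
  \begin{equation}\label{eq:step2}
    R_{J'}\,\partial\subseteq\LL.
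  \end{equation}

  Let $\tau$ be a derivation of $R$ that commutes with $\partial$ and
  preserves $R_{J'}$. For $g\in R_{J'}$ we have
  $[g\partial,x\tau]=g\tau-x\tau(g)\partial$. So~\eqref{eq:step2} shows
  that
  \begin{equation}\label{eq:step3}
    x\tau\in\LL\quad\text{implies}\quad R_{J'}\,\tau\subseteq\LL.
  \end{equation}
  It follows that $R_{J'}\partial_{l,i}\subseteq\LL$ for all $l<J$ and
  all $i$. It also follows, by~\eqref{eq:step1}, that
  $R_{J'}\xi_i^{(J)}\subseteq\LL$.

  We now remove the levels $J\le j<J'$ from the $\xi_i^{(J)}$, one at a
  time. Assume $R_{J'}\xi_i^{(j)}\subseteq\LL$ for all $i$. Given $i$,
  choose $i'\ne i$; this is possible because $m\ge2$.
  By~\eqref{eq:theta} and~\eqref{eq:rec}, the algebra $\LL$ contains
  \[h=x_{j,i'}\xi_{i'}^{(j)}=x_{j,i'}\partial_{j,i'},\qquad\text{and}\qquad
    [h,x\xi_i^{(j)}]=-x\theta_j\xi_i^{(j+1)}.\]
  So it contains
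  $x\partial_{j,i}=x\xi_i^{(j)}-x\theta_j\xi_i^{(j+1)}$,
  and~\eqref{eq:step3} gives $R_{J'}\partial_{j,i}\subseteq\LL$.

  This holds for all $i$. We may therefore apply the
  $\ad\partial_{j,1},\dots,\ad\partial_{j,m}$ to
  $x\theta_j\xi_i^{(j+1)}$, and obtain $x\xi_i^{(j+1)}\in\LL$.
  By~\eqref{eq:step3} again, $R_{J'}\xi_i^{(j+1)}\subseteq\LL$, and we
  may pass to level $j+1$. In the end $\LL$ contains
  $R_{J'}\partial_{l,i}$ for all $l<J'$ and all $i$.
\end{proof}

\subsection{Ideals}
\begin{prop}\label{prop:simple}
  Every non-zero subspace $\II\subseteq\LLp$ with
  $[\LL,\II]\subseteq\II$ contains $\LL$. In particular $\LL$ is
  simple, and $\LLp$ has no restricted ideals except $0$ and $\LLp$.
\end{prop}
\begin{proof}
  Consider a non-zero $w\in\II$, and $g\in R$ with $w(g)\ne0$. By
  Lemma~\ref{lem:contraction}, we may choose $j$ so large that
  $w\in\DD_j+\MM_j$ and that $g$ and $w(g)$ lie in $R_j$.
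  By~\eqref{eq:rec}, and because $\theta_j$ divides $\varphi_j$ and all
  the coefficients of $\eta^{(j)}$, we may write
  \[w=y+\theta_j\zeta\quad\text{with }y\in\DD_{j+1},\ \zeta\in\Der R.\]

  Put $\partial=\partial_{j+1,1}$, and consider $f\in\varpi_jR_{j+1}$.
  We have $f\theta_j=0$, $\partial(\theta_j)=0$ and $[y,\partial]=0$,
  so~\eqref{eq:bracket} gives $[w,f\partial]=w(f)\partial$. This
  element belongs to $\II$ by Proposition~\ref{prop:W}. Since
  \[w(gx_{j,1})-g\,w(x_{j,1})=w(g)x_{j,1}\neq0,\]
  it is non-zero for $f=x_{j,1}$ or for $f=gx_{j,1}$.

  So $\II$ contains $f'\partial$ for some non-zero $f'\in R$. Applying
  suitable $\ad\partial_{l,i}$ gives $\partial\in\II$. Then $\II$
  contains every $\partial_{l,i}=[\partial,x_{j+1,1}\partial_{l,i}]$.
  Given $u\in R$, choose $l'$ with $u\in R_{l'}$; then $\II$ contains
  $u\partial_{l,i}=[\partial_{l',1},x_{l',1}u\partial_{l,i}]$. Thus
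  $\W\subseteq\II$.

  Finally, by~\eqref{eq:decomp} at level $1$, each of the $\xi_i$ and
  $\eta$ is the sum of an element of $\W$ and an element
  $\theta_0\tau\in\LL$, with $\tau\in\{\xi_i^{(1)},\eta^{(1)}\}$. We
  have $\theta_0\tau=[\theta_0\tau,x_{0,1}\partial_{0,1}]\in\II$. So
  $S\subseteq\II$, and therefore $\LL\subseteq\II$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Algebraic elements}\label{ss:algebraic}
The idea is that a single derivation, together with its $p$th powers,
moves along only one of the $m$ directions that each alphabet offers.
Over a long stretch of levels it cannot use up the product of the top
monomials, and what hides behind that product stays nilpotent. The
levels $J_r$ were spaced so that no error term interferes along such a
stretch.

We first count the $p$th powers of a triangular derivation.

\begin{lem}\label{lem:order}
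  Consider $J<J'$, and
  \[y=y_J+\sum_{J\le l<J'}\sum_{i=1}^mf_{l,i}\partial_{l,i}\quad\text{with }
    y_J\in\DD_J,\ f_{l,i}\in R_l.\]
  Then $y$ is annihilated by a monic $p$-polynomial of degree $p^e$,
  with $e\le\dim\DD_J+\sum_{J\le l<J'}a_l$.
\end{lem}
\begin{proof}
  For $J\le l\le J'$, the derivation $y$ preserves $R_l$; let
  $y_l\in\DD_l$ be its restriction. The elements $y_J^{p^s}$ with
  $0\le s\le\dim\DD_J$ are linearly dependent, so $y_J$ is annihilated
  by a monic $p$-polynomial of degree at most $p^{\dim\DD_J}$.

  Suppose that the monic $p$-polynomial $P$ annihilates $y_l$, with
  $l<J'$. Let $\mathfrak a\subseteq\DD_{l+1}$ be the $R_l$-span of the
  $\partial_{l,i}^{p^s}$, for all $i$ and all $s\ge0$. Multiplication by
  $R_l$ commutes with the $\partial_{l,i}$. So $\mathfrak a$ is an
  abelian restricted Lie algebra, in which $u^{p^{a_l}}=0$ for all $u$;
  here we use $b_l\le a_l$.

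  Moreover, $\mathfrak a$ is normalized by $\DD_l$, and
  $y_{l+1}\in y_l+\mathfrak a$. By Jacobson's formula for the $p$th
  power of a sum, $y_{l+1}^{p^s}\in y_l^{p^s}+\mathfrak a$ for all
  $s$. So $P(y_{l+1})\in\mathfrak a$, and the monic $p$-polynomial
  $P^{p^{a_l}}$ annihilates $y_{l+1}$. The claim follows by induction
  on $l$.
\end{proof}

The next statement is a variant of~\cite[Lemma~5]{shestakov-z}.

\begin{lem}\label{lem:nilpotent}
  Let $\mm$ be a nilpotent ideal of $R$. Consider $y,\zeta\in\Der R$
  and $\varphi\in R$ such that $y^n(\varphi)\in\mm^2$ for all $n\ge0$.
  If a polynomial $P$ annihilates $y$, then a power of $P$ annihilates
  $y+\varphi\zeta$.
\end{lem}
\begin{proof}
  Every derivation maps $\mm^t$ into $\mm^{t-1}$ for $t\ge1$, with
  $\mm^0=R$. By Leibniz's rule the derivations
  \[v_n=(\ad y)^n(\varphi\zeta)=\sum_{s=0}^n\binom ns\,y^s(\varphi)\,(\ad y)^{n-s}(\zeta)\]
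  lie in $\mm^2\Der R$, so they map $\mm^t$ into $\mm^{t+1}$ for all
  $t\ge0$. The non-unital associative algebra $\NN$ that they generate
  is therefore nilpotent.

  Since $[y,\NN]\subseteq\NN$, we have
  $\Bbbk[y]\NN\subseteq\NN\,\Bbbk[y]$. So $\NN\,\Bbbk[y]$ is a nilpotent
  ideal of the algebra $\Bbbk[y]+\NN\,\Bbbk[y]$. It contains
  $P(y+v_0)-P(y)=P(y+\varphi\zeta)$.
\end{proof}

\begin{prop}\label{prop:algebraic}
  Every $w\in\LLp$ is annihilated by a non-zero $p$-polynomial, and so
  is $\ad w$.
\end{prop}
\begin{proof}
  By Lemma~\ref{lem:contraction}, there is $r$ such that
  $w\in\DD_J+\MM_J$ for $J=J_r$. Write $J'=J_{r+1}$ and
  $\varphi=\varphi_J=\theta_{J,J'}$. All coefficients of $\eta^{(J)}$
  are divisible by $\varphi$, and
  \[\xi_i^{(J)}=\sum_{J\le l<J'}\theta_{J,l}\partial_{l,i}+\varphi\,\xi_i^{(J')}.\]
  So $w=y+\varphi\zeta$, with $\zeta\in\Der R$ and with $y$ as in
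  Lemma~\ref{lem:order}.

  Let $P$, of degree $p^e$, be the $p$-polynomial given by that lemma.
  We have $\nu_l\ge a_l+1$ for all $l$, so by~\eqref{eq:J}
  \begin{equation}\label{eq:excess}
    \sum_{J\le l<J'}\nu_l\ \ge\ \sum_{J\le l<J'}a_l+\dim\DD_J+2\ \ge\ e+2.
  \end{equation}
  Let $\mm$ be the ideal of $R$ generated by
  $\varpi_0,\dots,\varpi_{J'-1}$; it is nilpotent. By~\eqref{eq:theta}
  and~\eqref{eq:excess} we have $\varphi\in\mm^{(p-1)(e+2)}$.

  The algebra $\Bbbk[y]$ is spanned by the $y^n$ with $n<p^e$. Writing
  $n=\sum_{s<e}n_sp^s$ in base $p$, we see that
  $y^n=\prod_{s<e}(y^{p^s})^{n_s}$ is a product of at most $(p-1)e$
  derivations. Each of them lowers the $\mm$-adic order by at most
  $1$. Therefore
  \[\Bbbk[y](\varphi)\subseteq\mm^{2(p-1)}\subseteq\mm^2.\]
  By Lemma~\ref{lem:nilpotent}, the $p$-polynomial $Q=P^{p^t}$
  annihilates $w$ for $t$ large enough. Finally,
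  $Q(\ad w)=\ad Q(w)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  Combine Propositions~\ref{prop:GK}, \ref{prop:simple}
  and~\ref{prop:algebraic}. The construction is defined over the prime
  field. For a field extension $\mathbb K/\Bbbk$, the natural map
  $(\Der R)\otimes\mathbb K\to\Der_{\mathbb K}(R\otimes\mathbb K)$ is
  injective, and identifies $\LL\otimes\mathbb K$ with the algebra
  constructed over $\mathbb K$. The same propositions therefore apply
  to it.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Concluding remarks}
Over a finite field, Proposition~\ref{prop:algebraic} says that the
sequence $w,w^p,w^{p^2},\dots$ is eventually periodic for every
$w\in\LLp$. The enveloping algebra of $\LL$ has intermediate growth,
by~\cite{smith}. In these two respects our algebras are the
counterparts of the groups in~\cite{nekrashevych:simple}.

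Those groups contain all finite groups. Likewise, the elements
$x_{j,1}\partial_{l,1}$ with $j,l<n$ span a copy of $\mathfrak{gl}_n$,
so $\LL$ contains $\mathfrak{gl}_n$ for all $n$. In particular $\LL$ is
not nil, and our method does not seem to adapt to that case: the
elements $x\partial$, which are not nilpotent, were the main tool
in~\S\ref{ss:simple}.

\begin{question}
  Does there exist a finitely generated, non-abelian, simple Lie
  algebra all of whose inner derivations are nilpotent?
\end{question}

We have only determined the growth up to a factor $n^{o(1)}$. For
$\alpha=1$ it is not linear, by Lemma~\ref{lem:lower}, and we do not
know whether a simple algebraic Lie algebra can have exactly linear
growth. Finally, everything above depends on the characteristic being
positive. We do not know whether a finitely generated simple Lie
algebra in characteristic $0$ can have Gelfand--Kirillov dimension
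strictly between $1$ and~$2$.

\end{document}
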